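\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,mathrsfs,hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\C}{\mathbb C}
\newcommand{\T}{\mathbb T}
\newcommand{\Sf}{\mathsf S}
\newcommand{\Mc}{\mathscr M}
\newcommand{\Xf}{\mathfrak X}
\newcommand{\Tk}{\mathcal T}
\newcommand{\Jk}{\mathcal J}
\newcommand{\Dk}{\mathcal D}
\newcommand{\cs}{\mathsf c}
\newcommand{\eps}{\varepsilon}
\newcommand{\om}{\omega}
\newcommand{\lam}{\lambda}
\newcommand{\sig}{\sigma}
\newcommand{\wt}{\widetilde}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\med}{med}

\begin{document}

\title{On substitution automorphisms with minimal self-joinings}
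\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Ergodic self-joinings are classified for the automorphism and for all tiling flows of a primitive substitution whose Perron--Frobenius eigenvalue is neither Pisot nor Salem. As a corollary, every weakly mixing system in this class is a finite extension of a flow with minimal self-joinings, or of a power of an automorphism with this property. The results apply to self-similar interval exchanges and to translation flows along pseudo-Anosov foliations.
\end{abstract}

\maketitle

\section{Introduction}

The subject of this paper is the joinings of substitution systems. We classify the ergodic self-joinings of a primitive substitution under one arithmetic assumption: its Perron--Frobenius eigenvalue has another Galois conjugate outside the closed unit disk. Bufetov and Solomyak \cite{BS22} derived singularity of the spectrum from the growth of their \emph{spectral cocycle} \cite{BS20} at Lebesgue-typical frequencies. To understand joinings one needs instead the frequencies that carry the spectral measure, and when the spectrum is singular these form a Lebesgue null set. We control them with the help of the Subspace Theorem, see Section 4.

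Our main result, Theorem \ref{thm1}, says that all ergodic self-joinings are relatively independent over the Kronecker factor, apart from finitely many finite-to-one joinings and their shifts. It holds for the $\Z$-action and for the $\R$-action with \emph{every} choice of tile lengths. In the weakly mixing case it produces a smallest non-trivial factor, over which the system is finite. This factor has minimal self-joinings of all orders, after taking a root in the case of $\Z$-actions (Theorem \ref{thm2}). Mild mixing follows, together with finiteness theorems for factors and centralizers and a criterion for disjointness. The non-Pisot substitutions of \cite[Example 5.1]{BS22} turn out to have minimal self-joinings themselves, see Section 5.1. The case of a Salem eigenvalue is not covered.

The model for such statements is Ratner's theorem on joinings of horocycle flows \cite{Ratner}. For substitutions of constant length, factors and homomorphisms were studied by Lema\'nczyk and Mentzen \cite{LM} and by Host and Parreau \cite{HP}, using that the system is a finite extension of an odometer. A weakly mixing substitution has no such base. King's theory of mixing systems of finite rank \cite{King} is not available either, because substitutions do not mix \cite{DK}.

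In the weakly mixing case, the classifications known to us concern particular examples and families. Minimal self-joinings were established for Chacon's automorphism by del Junco, Rahe and Swanson \cite{JRS}, and for the substitution $0\mapsto001$, $1\mapsto 11001$ by Son \cite{Son}. For certain exchanges of three intervals this was done by del Junco \cite{dJ} and by Ferenczi, Holton and Zamboni \cite{FHZ}. On the other hand, Chaika and Eskin \cite{CE} showed that a typical exchange of three intervals has a very large set of self-joinings. The positive results just cited use a shearing property: two orbits that separate soon match again after a bounded non-zero shift. Our proof does not use this property, and we do not know whether it holds for a general non-Pisot substitution.

Section 2 fixes the notation and states the results. They are deduced in Section 3 from three auxiliary statements, which are proved in Section 4. Section 5 contains examples, and the Appendix gives the Diophantine estimate that we need.

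\section{Background and statement of results}

\subsection{Substitution dynamical systems}
We refer to \cite{Queff,Sol,CS} for the facts recalled here. Let $\zeta$ be a primitive substitution on $d$ letters. Let $\Sf$ be its matrix, so that $\Sf(a,b)$ counts the letters $a$ in $\zeta(b)$, and let $\theta$ be the Perron--Frobenius eigenvalue. The substitution $\Z$-action is denoted by $(X_\zeta,T,\mu)$.

For $\vec s\in\R^d_+$, let $\Xf^{\vec s}$ be the space of tilings of $\R$ by intervals, those of type $a$ having length $s_a$, whose sequence of types lies in $X_\zeta$. The substitution $\R$-action is the flow $h_tx=x-t$ on $\Xf^{\vec s}$. It is uniquely ergodic, and its invariant measure is also denoted by $\mu$. We identify $X_\zeta$ with the set of tilings in $\Xf^{\vec 1}$ that have a vertex at the origin; then $T=h_1$.

Throughout the paper we assume
\begin{equation}\label{H}
\text{$\theta$ has a Galois conjugate $\theta'\ne\theta$ with $|\theta'|>1$.}
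\end{equation}
Necessarily $|\theta'|<\theta$. The embedding $\Q(\theta)\to\C$ that sends $\theta$ to $\theta'$ is written $z\mapsto z'$. Let $\vec e$ be a positive eigenvector of $\Sf^t$ with entries in $\Z[\theta]$. Then $\Sf^t\vec e\,'=\theta'\vec e\,'$. The flow on $\Omega:=\Xf^{\vec e}$ is called \emph{self-similar}. It is weakly mixing, since $\theta$ is not a Pisot number \cite{Sol}.

As $\theta$ is irrational, $\zeta$ is aperiodic. By Moss\'e's theorem \cite{Mosse}, each tiling is uniquely divided into \emph{tiles of level $n\geq 0$}, which correspond to the words $\zeta^n(a)$. Their lengths $s_{n,a}$ form the vector $\vec s_n=(\Sf^t)^n\vec s$, and $\theta^{-n}\vec s_n\to\beta\vec e$ for some $\beta>0$.

A bounded measurable function $f$ on $\Xf^{\vec s}$ is \emph{cylindrical of level $\ell$} if $f(x)$ depends only on the type of the level $\ell$ tile containing the origin and on the position of the origin in that tile. Cylindrical functions are dense in $L^2$. For $n\ge\ell$, the values of $f$ along a tile of level $n$ and type $a$ define its \emph{profile} $F_{n,a}$, a function on $[0,s_{n,a})$. The spectral measure is defined by $\langle f\circ h_t,f\rangle=\int e^{2\pi i\om t}\,d\sig_f(\om)$.

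\subsection{The spectral cocycle}
Write $\zeta(b)=u^b_1\dots u^b_{|\zeta(b)|}$. Following \cite{BS20,BS22}, put
\[
[\Mc_\zeta(\xi)]_{b,a}=\sum_{j:\,u^b_j=a}\exp\Bigl(-2\pi i\sum_{k<j}\xi_{u^b_k}\Bigr),\qquad \xi\in\R^d .
\]
The Fourier transforms $\widehat F_{n,a}(\om)=\int F_{n,a}(t)e^{-2\pi i\om t}dt$ form a vector $\widehat F_n(\om)\in\C^d$, and
\begin{equation}\label{coc}
\widehat F_{n+1}(\om)=\Mc_\zeta(\om\vec s_n)\,\widehat F_n(\om).
\end{equation}
Passing to a power of $\zeta$ changes neither the systems nor \eqref{H}. So we may fix a word $v$, with first letter $v_1$, such that $vv_1$ occurs in every $\zeta(b)$. Let $L_n$ be the $\vec s$-length of $\zeta^n(v)$.

The tiles of level $n$ that begin an occurrence of $\zeta^n(vv_1)$ fill a definite proportion of the line, and they reappear at distance $L_n$. Hence, as in \cite{DK,CS}, there is $c>0$ with
\begin{equation}\label{prig}
\liminf_n\mu(B\cap h_{-L_n}B)\ge c\,\mu(B)\quad\text{for all measurable }B,
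\end{equation}
and likewise for $T$. In particular, no non-trivial factor is mixing.

\subsection{Formulation of the main results}
A \emph{self-joining} of a $\Z$- or $\R$-action is a measure $\lam$ on the square of the space that is invariant under the diagonal action and has both marginals equal to $\mu$. Its \emph{shifts} are its images under $\mathrm{id}\times T^n$, respectively $\mathrm{id}\times h_t$. The shifts of the diagonal measure are called \emph{off-diagonal}.

We say that $\lam$ is \emph{at most $r$-to-one} if its conditional measures over either coordinate are carried by at most $r$ points. It is \emph{relatively independent over the Kronecker factor} if $\int f(x)g(y)\,d\lam=0$ for all $f,g\in L^2$ such that $\sig_f$ is continuous. For a weakly mixing action this means that $\lam=\mu\times\mu$.

An action has \emph{minimal self-joinings of order $k$} if each ergodic joining of $k$ copies of it is a product of off-diagonal joinings of groups of coordinates.

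\begin{theorem}\label{thm1}
Let $\zeta$ be a primitive substitution satisfying \eqref{H}. There is $r=r(\zeta)$ such that the following holds for the $\Z$-action, and for the $\R$-action with any $\vec s\in\R^d_+$. Up to shifts, there are at most $r$ ergodic self-joinings that are not relatively independent over the Kronecker factor. Each of them is at most $r$-to-one.
\end{theorem}

\begin{theorem}\label{thm2}
Let $\zeta$ and $r$ be as in Theorem \ref{thm1}.

{\rm(i)} If the flow on $\Xf^{\vec s}$ is weakly mixing, then it is an at most $r$-to-one extension of a flow with minimal self-joinings of all orders.

{\rm(ii)} If the $\Z$-action is weakly mixing, then it is an at most $r$-to-one extension of $R^k$, where $1\le k\le r$ and $R$ is an automorphism with minimal self-joinings of all orders.
\end{theorem}

We call the factor in Theorem \ref{thm2} the \emph{core} of the action.

\begin{corollary}\label{cor}
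Consider a weakly mixing $\Z$- or $\R$-action of a primitive substitution satisfying \eqref{H}.

{\rm(i)} It has finitely many factors, and every non-trivial factor contains the core.

{\rm(ii)} It is mildly mixing, and the acting group has index at most $r$ in its centralizer.

{\rm(iii)} Two such actions of the same group are disjoint, unless their cores are isomorphic.
\end{corollary}

\subsection{Discussion}
The finite extension cannot be omitted in general, since a finite extension of a substitution may again be a weakly mixing substitution. Covers of translation surfaces give examples. We do not identify the core in general. Weak mixing of the $\Z$-action can be checked by the criteria of \cite{Host,FMN}.

If $\theta$ is a Pisot number, the self-similar flow is a finite extension of its Kronecker factor \cite{BK}, so all its ergodic self-joinings are finite-to-one. Among self-similar flows, only the Salem case is therefore left out. Its spectral theory is delicate, see \cite{MS}.

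The proof of Theorem \ref{thm1} compares two estimates for the number of offsets between the tiles of level $n$ in two correlated tilings.

The first estimate says that a given pattern can correlate with only polylogarithmically many translates of a tile (Proposition \ref{prop-few}). This is an uncertainty principle, and the gain from one scale to the next is in the spirit of Dyatlov and Jin \cite{DJ}. It requires the spectral measure to split at every scale. To prove this we start from the Riesz product estimate and the Erd\H os--Kahane type argument of \cite{BS14}, where \eqref{H} is used to get a logarithmic modulus of continuity. We combine them with a bound for sparse sums of powers of $\theta'$, obtained as in the work of Corvaja and Zannier on lacunary series \cite{CZ}.

The second estimate says that the conjugate $\theta'$ creates polynomially many offsets, unless a certain H\"older curve is the same for both tilings. That non-Pisot numbers produce infinitely many offsets is familiar from fault lines in planar tilings \cite{FR}. The curve is the one studied by Dumont, Kamae and Takahashi \cite{DKT} and by Bufetov \cite{Buf}.

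\section{Proofs of the main results}

Let $\sig$ be the continuous part of the spectral measure of a cylindrical function on $\Xf^{\vec s}$. For a finite non-empty set $\Tk\subset\R$ put
\[
V(\Tk)=\min_\nu\int\Bigl|\sum_{\tau\in\Tk}\nu(\tau)e^{2\pi i\om\tau}\Bigr|^2d\sig(\om),
\]
where $\nu$ runs over the probability vectors on $\Tk$.

\begin{prop}\label{prop-few}
For every $\eps>0$ there are $t_0,C,l$ with the following property. Suppose that $\Tk$ is $\Delta$-separated with $\Delta\ge t_0$, and that $\diam\Tk\le M\Delta$ with $M\ge2$. If $V(\Tk)\ge\eps^2$, then $\#\Tk\le C(\log M)^l$.
\end{prop}

Next we define the curve. A tiling $x\in\Omega$ has tiles of every level $n\in\Z$, of lengths $\theta^ne_a$; the negative levels are obtained by subdivision. Let $Z:\Omega\to\Omega$ be the homeomorphism that expands by $\theta$ and subdivides.

Assign the increment $(\theta')^ne_a'$ to each tile of level $n$ and type $a$. This is consistent with subdivision. An interval of length at most $\theta^n$ between two vertices is a union of tiles of levels at most $n+O(1)$, with a bounded number of tiles of each level. Since $|\theta'|>1$, these increments come from a unique continuous function $\Phi_x:\R\to\C$ with $\Phi_x(0)=0$, and
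\begin{equation}\label{hold}
|\Phi_x(t)-\Phi_x(u)|\le C|t-u|^\alpha,\qquad \alpha=\log|\theta'|/\log\theta\in(0,1).
\end{equation}
The increments of $\Phi_x$ on an interval depend only on the level $0$ tiles that meet it. The map $x\mapsto\Phi_x$ is continuous for locally uniform convergence, and
\[
\Phi_{h_tx}(u)=\Phi_x(t+u)-\Phi_x(t),\qquad \Phi_{Zx}(\theta t)=\theta'\Phi_x(t).
\]

\begin{lemma}\label{lem-curve}
{\rm(i)} There is $r$ such that $\#\{y\in\Omega:\Phi_y=\Phi_x\}\le r$ for all $x\in\Omega$.

{\rm(ii)} If $x,y\in\Omega$ and $\Phi_x(t)-\Phi_y(t)=o(|t|^\alpha)$ as $|t|\to\infty$, then there is a unique $\cs\in\R$ such that $\Phi_x=\Phi_{h_\cs y}$.
\end{lemma}

The last auxiliary statement is essentially due to Ryzhikov \cite{Ryz}.

\begin{lemma}\label{lem-order}
A weakly mixing, non-mixing $\Z$- or $\R$-action with minimal self-joinings of order $2$ has minimal self-joinings of all orders.
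\end{lemma}

For $x\in\Xf^{\vec s}$, let $\wt x\in\Omega$ be the tiling obtained by stretching each tile of type $a$ linearly to length $e_a$, keeping the origin fixed. The map $x\mapsto\wt x$ is a homeomorphism. It takes orbits to orbits and is uniformly bi-Lipschitz along them.

\begin{proof}[Proof of Theorem \ref{thm1}]
Let $\lam$ be an ergodic self-joining of the flow on $\Xf^{\vec s}$ that is not relatively independent over the Kronecker factor.

\smallskip
\emph{Step 1. For $\lam$-a.e.\ $(x,y)$ we have $\Phi_{\wt x}(t)-\Phi_{\wt y}(t)=o(|t|^\alpha)$.}

There are a function $f_0$ with continuous spectral measure and a cylindrical function $g$, $|g|\le1$, such that $\kappa_0:=|\int f_0(x)g(y)\,d\lam|>0$. Choose a cylindrical $f$ with $\|f-f_0\|_2<\eta$, where $\eta<\kappa_0/4$ will be specified below. Then the discrete part of $\sig_f$ has mass at most $\eta^2$. Let $\sig$ be the continuous part of $\sig_f$, and put $\kappa_1=\int f(x)g(y)\,d\lam$, so that $|\kappa_1|>3\kappa_0/4$. For a.e.\ $(x,y)$,
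\begin{equation}\label{erg}
\int_0^tf(h_ux)g(h_uy)\,du=\kappa_1t+o(|t|),\qquad |t|\to\infty .
\end{equation}
Fix such a pair and a large integer $K$, and let $n\to\infty$. The constants $c,C,l$ below depend on neither $n$ nor $K$.

Let $q_i$ be the vertices of level $n$ of $y$, with $q_0\le0<q_1$. We consider only those $i$ for which $[q_i,q_{i+1}]\subset[-\theta^{n+K},\theta^{n+K}]$. Let $p_i$ be the last vertex of level $n$ of $x$ with $p_i\le q_i$, and put $\tau_i=q_i-p_i\in[0,C\theta^n]$.

Fix $k_0$ so large that the $k_0$ tiles of level $n$ of $x$ following $p_i$ always cover $[q_i,q_{i+1}]$. The \emph{class} of $i$ is the pair $(b,w)$, where $b$ is the type of the tile $[q_i,q_{i+1}]$ and $w$ is the word formed by these $k_0$ tiles. The number of classes is bounded.

Let $\Tk$ be the set of the offsets $\tau_i$ in a class $(b,w)$. Let $F_{n,w}$ be the concatenation of the profiles of $f$ along $w$, and let $G_{n,b}$ be the profile of $g$. By \eqref{erg}, uniformly in $\tau\in\Tk$,
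\[
\frac1{s_{n,b}}\int_0^{s_{n,b}}F_{n,w}(t+\tau)G_{n,b}(t)\,dt=\kappa_1+o(1).
\]
Average this over any probability vector $\nu$ on $\Tk$ and apply the Cauchy--Schwarz inequality. For large $n$ we get
\[
\int_0^{s_{n,b}}\Bigl|\sum_\tau\nu(\tau)F_{n,w}(t+\tau)\Bigr|^2dt\ge \frac{\kappa_0^2}4\,s_{n,b}.
\]
In any tiling, the occurrences of $w$ at level $n$ have density at least $c\theta^{-n}$, and they overlap with bounded multiplicity. By the ergodic theorem,
\[
\Bigl\|\sum_\tau\nu(\tau)f\circ h_\tau\Bigr\|_2^2\ge c_0\kappa_0^2,
\]
where $c_0>0$ depends only on $\zeta$ and $\vec s$. We choose $\eta$ with $\eta^2\le c_0\kappa_0^2/2$. Then
\begin{equation}\label{Vbig}
V(\Tk)\ge c_0\kappa_0^2/2,
\end{equation}
and the same bound holds for all non-empty subsets of $\Tk$.

Let $\vec w_i\in\Z^d$ count, by type, the level $n$ tiles of $y$ from $q_0$ to $q_i$ minus the level $n$ tiles of $x$ from $p_0$ to $p_i$. The counts are taken with negative sign when $i<0$. Then
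\[
\vec w_0=0,\qquad |\vec w_{i+1}-\vec w_i|\le C,\qquad|\vec w_i|\le C\theta^K .
\]
Put $z_i=\langle\vec e,\vec w_i\rangle\in\Z[\theta]$. We have
\[
\tau_i-\tau_0=\langle\vec s_n,\vec w_i\rangle=\theta^n(\beta z_i+o(1)).
\]
In particular $|z_i|\le C$. All the conjugates of $z_i$ are $O(\theta^K)$, and a non-zero algebraic integer has norm at least $1$ in modulus. So $z_i\ne z_j$ implies $|z_i-z_j|\ge c\theta^{-dK}$, and hence $|\tau_i-\tau_j|\ge c\theta^{n-dK}$ for large $n$.

Apply Proposition \ref{prop-few} in each class, using \eqref{Vbig}, with $\Delta=c\theta^{n-dK}$ and $M=C\theta^{dK}$. It shows that $z_i$ takes at most $CK^l$ values. The sequence $z_i'$ vanishes at $i=0$, moves by bounded steps, and takes the same number of values. Therefore
\begin{equation}\label{zsmall}
|z_i'|\le CK^l .
\end{equation}

Let $\wt q_i$ and $\wt p_i$ be the vertices of $\wt y$ and $\wt x$ that correspond to $q_i$ and $p_i$. Both $\wt q_0$ and $\wt p_0$ are $O(\theta^n)$, and $\wt q_i-\wt p_i=\wt q_0-\wt p_0+\theta^nz_i=O(\theta^n)$. By the definition of $\Phi$,
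\[
\bigl(\Phi_{\wt y}(\wt q_i)-\Phi_{\wt y}(\wt q_0)\bigr)-\bigl(\Phi_{\wt x}(\wt p_i)-\Phi_{\wt x}(\wt p_0)\bigr)=(\theta')^nz_i'.
\]
The points $\wt q_i$ are $C\theta^n$-dense in $[-c\theta^{n+K},c\theta^{n+K}]$. So \eqref{hold} and \eqref{zsmall} give $|\Phi_{\wt x}-\Phi_{\wt y}|\le CK^l|\theta'|^n$ on this interval, for all large $n$. Consequently
\[
\limsup_{|t|\to\infty}\frac{|\Phi_{\wt x}(t)-\Phi_{\wt y}(t)|}{|t|^\alpha}\le CK^l|\theta'|^{-K}.
\]
Letting $K\to\infty$ completes Step 1.

\smallskip
\emph{Step 2. The displacement.}
Call $x,y\in\Xf^{\vec s}$ \emph{related} if $\Phi_{\wt x}=\Phi_{h_\cs\wt y}$ for some $\cs\in\R$. By \eqref{hold} and Lemma \ref{lem-curve}(ii), the number $\cs=\cs(x,y)$ is then unique. This is a Borel equivalence relation, and $\cs(x,y)+\cs(y,z)=\cs(x,z)$. By Lemma \ref{lem-curve}(i), each class is a union of at most $r$ orbits.

Call a related pair \emph{synchronous} if the upper density of the set
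\[
\{t>0:|\cs(h_tx,h_ty)|>M\}
\]
tends to $0$ as $M\to\infty$. This too is a Borel equivalence relation whose classes are unions of at most $r$ orbits. Let $\Jk$ be the set of ergodic self-joinings carried by synchronous pairs. Step 1, Lemma \ref{lem-curve}(ii) and the ergodic theorem show that $\lam\in\Jk$.

For a synchronous pair, let $\delta(x,y)$ be the unique $\delta$ such that $\cs(x,h_\delta y)=0$. Note that $|\delta(x,y)|\le C|\cs(x,y)|$. Let $\med(x,y)$ be the infimum of those $u$ for which $\{t>0:\delta(h_tx,h_ty)\le u\}$ has lower density at least $1/2$. It is finite, and
\[
\med(h_ux,y)=\med(x,y)+u,\qquad \med(x,h_uy)=\med(x,y)-u .
\]
Choose points $x_1,\dots,x_k$, one on each orbit of the synchronous class of $x$, and define the \emph{displacement}
\[
D(x,y)=\frac1k\sum_{i=1}^k\bigl(\med(y,x_i)-\med(x,x_i)\bigr).
\]
It does not depend on the choice of the $x_i$. Taking those with $\cs(x,x_i)=0$ shows that $D$ is a Borel function. By construction,
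\begin{equation}\label{disp}
D(x,y)+D(y,z)=D(x,z),\qquad D(x,h_ux)=u .
\end{equation}
Write $x\approx y$ if the pair is synchronous and $D(x,y)=0$. By \eqref{disp}, this is a flow-invariant Borel equivalence relation with at most $r$ points in each class.

\smallskip
\emph{Step 3. Conclusion.}
By \eqref{disp}, the function $D$ is invariant under the diagonal flow. So for each $\lam\in\Jk$ it equals a constant $D(\lam)$ almost everywhere, and exactly one shift of $\lam$ is carried by the relation $\approx$. Thus $\lam$ is at most $r$-to-one.

Distinct ergodic joinings are mutually singular, so their conditional measures over a.e.\ $x$ are mutually singular too. Hence at most $r$ of them are carried by $\approx$. This proves the theorem for flows.

Now let $\lam$ be an ergodic self-joining of $T$. Then $\widehat\lam=\int_0^1(h_u\times h_u)_*\lam\,du$ is an ergodic self-joining of the flow on $\Xf^{\vec 1}$, and it determines $\lam$. Extend functions on $X_\zeta$ by $f(h_ux)=f(x)$ for $0\le u<1$. This preserves both continuity of the spectral measure and the integral of $f(x)g(y)$. So if $\lam$ is not relatively independent over the Kronecker factor, then $\widehat\lam\in\Jk$.

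In that case $\lam$ is also carried by synchronous pairs of constant displacement, so it is at most $r$-to-one. Finally, if $\widehat\lam_1$ is the shift of $\widehat\lam_2$ by $u$, then $u\in\Z$, because under both joinings the two tilings have the same vertices. Therefore there are at most $r$ such $\lam$ up to shifts by powers of $T$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm2}]
By weak mixing and the previous proof, an ergodic self-joining is either the product measure or is carried by synchronous pairs of constant displacement. We record one consequence of \eqref{disp}. Given two joinings $\lam_1,\lam_2$ of the second kind, take a typical ergodic component of their relatively independent product over a common coordinate. Its third two-dimensional marginal, which we call a \emph{composition} of $\lam_1$ and $\lam_2$, is an ergodic joining with displacement $D(\lam_1)+D(\lam_2)$.

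(i) The quotient of $\Xf^{\vec s}$ by the finite Borel relation $\approx$ is a factor with fibers of at most $r$ points. An ergodic self-joining of a factor lifts to an ergodic self-joining of the whole system. The lift is either the product measure or is carried by $\{y\approx h_ux\}$ for some $u$. So the quotient has minimal self-joinings of order $2$. It is not mixing, by \eqref{prig}, and Lemma \ref{lem-order} applies.

(ii) Let $T_*$ be the quotient of $T$ by the restriction of $\approx$ to $X_\zeta$. The displacements of the non-product ergodic self-joinings of $T$ form a group, by composition and symmetry. This group contains $\Z$ with index $k\le r$, so it equals $\frac1k\Z$.

By \eqref{disp}, the rule ``$R[x]=[y]$ if $D(x,y)=1/k$'' is a well-defined injective partial map on $\approx$-classes. A joining with displacement $1/k$ projects to its graph. So $R$ is a measure-preserving automorphism, $R^j$ corresponds to displacement $j/k$, and $R^k=T_*$.

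As in (i), every ergodic self-joining of $T_*$ is the product measure or the graph of a power of $R$. These measures are $R\times R$-invariant, so they are also all the ergodic self-joinings of $R$. Now apply \eqref{prig} and Lemma \ref{lem-order}.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor}]
(i) Given a non-trivial factor, consider the ergodic self-joinings of the system that project to the diagonal of the factor. None of them is the product measure. No two are shifts of each other, since the action on the factor is free. So they form a finite set. This set is closed under composition, hence all its members have displacement zero.

The relatively independent self-joining over the factor is a convex combination of these joinings, so it is carried by $\approx$. This means that the factor contains the core. The finite set also determines the factor, whose functions are exactly those satisfying $f(x)=f(y)$ for all its members. Hence there are at most $2^r$ non-trivial factors.

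(ii) Elements of the centralizer give non-product ergodic self-joinings, and this bounds the index. A non-trivial rigid factor would contain the core, which would then be rigid. An action with minimal self-joinings is not rigid, as we recall in Section 4.4.

(iii) The cores are prime by (i), and they are simple of all orders in the sense of \cite{JR}. In the case of $R^k$, this is seen by averaging a pairwise independent joining over the powers of $R$. The average is the product measure, which is ergodic for $R^k$, so the joining itself is the product measure.

Simple actions with no common factor are disjoint \cite[Section 4]{JR}. So non-isomorphic cores are disjoint. Since the fibers over the cores are finite, any joining of the two systems is then absolutely continuous with respect to the product measure. The product measure is ergodic, so the two coincide.
\end{proof}

\section{Proofs of auxiliary results}

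In Sections 4.1 and 4.2, $f$ is a cylindrical function of level $\ell$ and $\sig$ is the continuous part of $\sig_f$. Constants may depend on $\zeta$, $\vec s$ and $f$.

\subsection{The cocycle at spectrally typical frequencies}
Let $P$ be the characteristic polynomial of $\Sf$, and let $\|P\|_1$ be the sum of the moduli of its coefficients. Write $\|\cdot\|_\T$ for the distance to the nearest integer. Call a time $n\ge 0$ \emph{active} for $\om\in\R$ if
\[
\|\om L_n\|_\T\ge(4\|P\|_1)^{-1}.
\]
Let $N_\om[a,b)$ be the number of active times in $[a,b)$.

Let $\Dk_n$ be the partition of $\R$ into the intervals $[k\theta^{-n},(k+1)\theta^{-n})$. Equip $\C^d$ with the norm $\|u\|=\max_a|u_a|/e_a$, and put
\[
Q_n(\om)=\theta^{-2n}\|\widehat F_n(\om)\|^2,\qquad n\ge\ell.
\]

\begin{lemma}\label{lem-Q}
There are $\rho<1$ and $C$ such that, for all $n\ge\ell$:

{\rm(i)} $Q_{n+1}\le Q_n$, and $Q_{n+1}(\om)\le\rho\, Q_n(\om)$ if $n$ is active for $\om$;

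{\rm(ii)} $\sum_{I\in\Dk_n}\sup_IQ_n\le C$;

{\rm(iii)} $\sig(E)\le C\sup_EQ_n$ for every Borel set $E$ with $\diam E\le\theta^{-n}$.
\end{lemma}

\begin{proof}
(i) This is the estimate of \cite{BS14}. The entries of $\Mc_\zeta(\om\vec s_n)$ are dominated by those of $\Sf^t$, which has norm $\theta$. In every row, the entry in column $v_1$ contains two terms with ratio $e^{-2\pi i\om L_n}$. Therefore $\|\Mc_\zeta(\om\vec s_n)\|\le\theta(1-c\|\om L_n\|_\T^2)$, and we apply \eqref{coc}.

(ii) Let $F=F_{n,a}$. For $I\in\Dk_n$ we have
\[
\sup_I|\widehat F|^2\le\theta^n\int_I|\widehat F|^2+2\int_I|\widehat F|\,\Bigl|\frac{d\widehat F}{d\om}\Bigr| .
\]
The function $F$ is bounded and supported in $[0,C\theta^n]$. By Plancherel's theorem, the sum over $I$ is at most $C\theta^n\|F\|_2^2\le C\theta^{2n}$.

(iii) Write $f=\sum_af_a$, where $f_a$ is the restriction of $f$ to the level $n$ tiles of type $a$. Then $\sig\le d\sum_a\sig_{f_a}$. Take $\om_0\in E$ and put $\phi(t)=e^{2\pi i\om_0t}\mathbf 1_{[0,c\theta^n]}(t)$, where $c\le1/2$ is so small that $c\theta^n<s_{n,a}$ for all $n$ and $a$.

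Let $g_a$ be the cylindrical function of level $n$ that has profile $\phi$ on tiles of type $a$ and vanishes on the others. With convolution taken along orbits, $\phi*f_a=F_{n,a}*g_a$. Hence $|\widehat\phi|^2\sig_{f_a}=|\widehat F_{n,a}|^2\sig_{g_a}$. Since $\sig_{g_a}(\R)\le1$ and $|\widehat\phi|\ge c\theta^n/2$ on $E$, the claim follows.
\end{proof}

The next lemma says that two frequencies which have just separated cannot both stay almost inactive. It is here that the Subspace Theorem enters.

\begin{lemma}\label{lem-sep}
There is $c_1\in(0,1]$ such that for every $A>0$ there is $m_0$ with the following property. If $\theta^{-b-1}<|\om_1-\om_2|\le\theta^{-b}$ and $m_0\le m\le c_1b$, then
\[
N_{\om_1}[b,b+m)+N_{\om_2}[b,b+m)>A\log m .
\]
\end{lemma}

\begin{proof}
Choose $c_1$ so that $|\theta'|^{1+c_1}\le\theta$. Let $\eta=\om_1-\om_2$, let $k_n$ be a nearest integer to $\eta L_n$, and let $\mathsf E$ denote the shift on sequences. We have $P(\mathsf E)L=0$, so the integers $u_n=(P(\mathsf E)k)_n$ are bounded. Moreover, $u_n=0$ unless one of $n,\dots,n+d$ is active for $\om_1$ or for $\om_2$.

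Write $P(z)=(z-\theta)P_1(z)$ and put $y_n=(P_1(\mathsf E)k)_n\in\Z[\theta]$. Then
\begin{equation}\label{rec}
y_{n+1}=\theta y_n+u_n,\qquad y'_{n+1}=\theta'y'_n+u_n .
\end{equation}
The sequence $P_1(\mathsf E)L$ is annihilated by $\mathsf E-\theta$, so it equals $\beta_1\theta^n$. Here $\beta_1=P_1(\theta)\lim\theta^{-n}L_n\ne0$, because $\theta$ is a simple root of $P$. In the same way, the conjugate of $P_1$ sends $L$ to $\beta_2(\theta')^n$ for some $\beta_2\in\C$. Thus
\[
y_n=\beta_1\eta\,\theta^n+O(1),\qquad y'_n=\beta_2\eta\,(\theta')^n+O(1).
\]
It follows that $y_n\ne0$ for $n\ge b+m/2$ when $m$ is large, and that $|y_n'|\le C$ for $n\le b+m$. Also $y_b$ lies in a fixed finite set, since $k_b,\dots,k_{b+d}$ are bounded.

Suppose that the conclusion fails. Then at most $N=(d+1)A\log m$ of the $u_n$ with $b\le n<b+m-d$ are non-zero. For large $m$, a run of at least $\sqrt m$ zeros therefore begins at some $n\ge b+m/2$ and ends before $b+m-d$. By \eqref{rec},
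\[
0<|y_n'|\le C|\theta'|^{-\sqrt m}.
\]
On the other hand,
\[
y_n'=y_b'(\theta')^{n-b}+\sum_{b\le i<n}u_i(\theta')^{n-1-i}
\]
has at most $N+1$ non-zero terms, with coefficients in a fixed finite set. Lemma \ref{lem-sparse}, with $\eps^{-1}=4(d+1)A$, gives $|y_n'|\ge\exp(-Cm^{1/4})$. For large $m$ this is a contradiction.
\end{proof}

\begin{lemma}\label{lem-active}
For all large $m$,
\[
\limsup_{n\to\infty}\sig\{\om:\,N_\om[n,n+m^2)<m\}\le C/m .
\]
\end{lemma}

\begin{proof}
Fix $A\ge1$ with $\rho^A\le e^{-15}$. We first show that, if $m$ is large and $\max(\ell,m/c_1)\le a_0<j$, then
\begin{equation}\label{gap}
\sig\{\om:\,N_\om[j-m,j)=0,\ N_\om[a_0,j)\ge A\log m\}\le C(j-a_0)m^{-15}.
\end{equation}
Let $N=\lceil A\log m\rceil$. For each $\om$ in this set there is $a\in[a_0,j-m)$ with $N_\om[a,j)=N$. Fix $a$ and $I\in\Dk_a$, and let $E$ be the set of such $\om\in I$.

Two distinct points of $E$ determine an integer $b\ge a$ as in Lemma \ref{lem-sep}. If $b\le j-m$, then together they have at most $2N\le3A\log m$ active times in $[b,b+m)$, contrary to that lemma. Hence $\diam E\le\theta^{-(j-m)}$. By Lemma \ref{lem-Q},
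\[
\sig(E)\le C\sup_EQ_{j-m}\le C\rho^N\sup_IQ_a .
\]
Summing over $I$ and $a$, with Lemma \ref{lem-Q}(ii), gives \eqref{gap}.

Next, call $j$ \emph{quiet} for $\om$ if $N_\om[j-\lfloor j^{1/5}\rfloor,j)=0$. We claim that $\sig$-a.e.\ $\om$ has only finitely many quiet times.

Apply \eqref{gap} with $m=\lfloor j^{1/5}\rfloor$ and $a_0=\lceil j/2\rceil$; the resulting bound is $O(j^{-2})$. By the Borel--Cantelli lemma, for a.e.\ $\om$ there is $j_1$ such that every quiet $j\ge j_1$ satisfies $N_\om[j/2,j)<A\log j$. We may take $j_1$ large, and then there is another quiet time in $[j/2,2j/3]$.

Suppose that such an $\om$ has infinitely many quiet times. Descending from an arbitrarily large one, we cover an arbitrarily long initial part of $[j_1,\infty)$ by intervals $[j/2,j)$ with $j$ quiet. Consecutive values of $j$ have ratio at least $3/2$, so at most four of these intervals meet a given $[b,2b)$. Thus
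\[
N_\om[b,2b)\le4A\log(4b)\quad\text{for all }b\ge j_1 .
\]
By Lemma \ref{lem-sep}, applied with $9A$ and $m=\lfloor c_1b\rfloor$, the frequencies that have this property for a given $j_1$ form a uniformly discrete set. Since $\sig$ has no atoms, the claim follows.

Finally, fix a large $j$. Let $B_m$ be the set of $\om$ for which $[j-m^2,j)$ contains $m$ consecutive inactive times. Suppose that $m^4\le j/2$ and $\om\in B_m\setminus B_{m^2}$. Then $N_\om[j_2-m,j_2)=0$ for some $j_2\in(j-m^2,j]$, while $N_\om[j-m^4,j_2)\ge m^2-1\geq A\log m$. By \eqref{gap},
\[
\sig(B_m\setminus B_{m^2})\le Cm^2m^4m^{-15}\le C/m .
\]
Apply this to $m,m^2,m^4,\dots$, stopping at the first term $m_*$ with $m_*^4>j/2$. Then $m_*^2\le j/2$ and $m_*\geq j^{1/5}$, so every point of $B_{m_*}$ has a quiet time in $[j/2,j]$. By the claim, $\sig(B_{m_*})\to0$ as $j\to\infty$.

Therefore $\sig(B_m)\le C/m+o(1)$. Outside $B_m$ we have $N_\om[j-m^2,j)\ge m$, and the lemma follows.
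\end{proof}

\subsection{Proof of Proposition \ref{prop-few}}
In this subsection $\|\cdot\|$ is the norm of $L^2(\sig)$.

\begin{lemma}\label{lem-gain}
For every $\eps>0$ there are $\gamma,\kappa\in(0,1/2)$ and $t_0$ with the following property. Let $|t|\ge t_0$, and let $\phi_i(\om)=\int e^{2\pi i\om u}d\nu_i(u)$, where $\nu_1,\nu_2$ are probability measures on $[-\kappa|t|,\kappa|t|]$. If $\|\phi_1\|\ge\eps$, then $\|e^{2\pi i\om t}\phi_1-\phi_2\|\ge\gamma$.
\end{lemma}

\begin{proof}
Choose $n$ with $\theta^{n-1}<4|t|\le\theta^n$, and let $W=\{\om:N_\om[n,n+m^2)\ge m\}$. Call $I\in\Dk_n$ \emph{good} if
\[
\sup_IQ_n\le K\sig(I)\qquad\text{and}\qquad\sig(I\cap W)\ge\sig(I)/2 .
\]
By Lemma \ref{lem-Q}(ii), the other intervals have total mass at most $C/K+2\sig(\R\setminus W)$. Choose first $K$, then $m$, then $t_0$ large. By Lemma \ref{lem-active}, this mass is then at most $\eps^2/4$.

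Let $I$ be good, and let $E\subset I$ have diameter at most $\theta^{-n-m^2}$. By Lemma \ref{lem-Q},
\[
\sig(E\cap W)\le C\rho^mK\sig(I)\le\sig(I)/4,
\]
provided $m$ was chosen large enough. Hence $\sig(I\setminus E)\ge\sig(I)/4$.

Put $\gamma_1=\theta^{-m^2-1}/2$. For any $z\in\C$, the set $\{\om\in I:|e^{2\pi i\om t}-z|<\gamma_1\}$ has diameter at most $\theta^{-n-m^2}$. Therefore
\begin{equation}\label{local}
\int_I|z_1e^{2\pi i\om t}-z_2|^2d\sig\ge\tfrac14\gamma_1^2|z_1|^2\sig(I)\qquad\text{for all }z_1,z_2\in\C.
\end{equation}

The functions $\phi_i$ are bounded by $1$ and vary by at most $2\kappa$ on each $I\in\Dk_n$. Replace them by step functions and sum \eqref{local} over the good intervals. For small $\kappa$ this gives
\[
\|e^{2\pi i\om t}\phi_1-\phi_2\|\ge\tfrac12\gamma_1\bigl((\eps-C\kappa)^2-\eps^2/4\bigr)^{1/2}-C\kappa\ \ge\ \gamma_1\eps/4 . \qedhere
\]
\end{proof}

Now fix $\eps$, and take $\gamma,\kappa,t_0$ from the lemma. Note that $V\le\sig(\R)$, and that $V$ does not decrease when we pass to a subset.

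Suppose that $V(\Tk)\ge\eps^2$, and let $\Tk_1,\Tk_2\subset\Tk$ be at distance at least $t\ge t_0$ from each other and have diameters at most $\kappa t$. Let $\psi_1,\psi_2$ be the exponential sums that realize $V(\Tk_1)$ and $V(\Tk_2)$. Lemma \ref{lem-gain} gives $\|\psi_1-\psi_2\|\ge\gamma$. By the parallelogram law,
\begin{equation}\label{drop}
V(\Tk)\le\bigl\|\tfrac12(\psi_1+\psi_2)\bigr\|^2\le\max\{V(\Tk_1),V(\Tk_2)\}-\gamma^2/4 .
\end{equation}

Let $n_l(M)$ be the largest cardinality of a set $\Tk$ that satisfies the hypotheses of the proposition, for some $\Delta\geq t_0$, and also has $V(\Tk)>\sig(\R)-l\gamma^2/4$. Then $n_0(M)=0$, and $n_l(M)\le5$ for $M\le4$.

Let $\Tk$ be such a set, with $l\ge1$ and $M\ge4$, and put $t=M\Delta/4$. Cut $\Tk$ into at most $4/\kappa+1$ pieces of diameter at most $\kappa t$. A piece with $V>\sig(\R)-(l-1)\gamma^2/4$ has at most $n_{l-1}(M)$ points. By \eqref{drop}, any two of the remaining pieces are at distance less than $t$, so their union has diameter at most $2t=M\Delta/2$. Hence
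\[
n_l(M)\le n_l(M/2)+(4/\kappa+1)\,n_{l-1}(M).
\]
By induction, $n_l(M)\le C_l(\log M)^l$. For $l\ge4\sig(\R)/\gamma^2$ the extra condition on $V(\Tk)$ holds automatically, and the proposition follows. \qed

\subsection{Proof of Lemma \ref{lem-curve}}
We first show that the curve has no short periods: there is $c_2>0$ such that
\begin{equation}\label{per}
\begin{gathered}
\text{if $\Phi_x(t+\eta)-\Phi_x(t)$ is constant on an interval of length $L$,}\\
\text{then $\eta=0$ or $|\eta|\ge c_2L$.}
\end{gathered}
\end{equation}
Suppose not. Applying powers of $Z$ and translations, we find $x_i\in\Omega$ and positive $\eta_i\to0$ such that $\Phi_{x_i}(k\eta_i)=k\Phi_{x_i}(\eta_i)$ for all integers $0\le k\le1/\eta_i$. Let $x$ be a limit point of the $x_i$. By \eqref{hold}, $\Phi_x$ is linear on $[0,1]$. But its slope across a tile of level $-n$ and type $a$ is $(\theta/\theta')^ne'_a/e_a$, which is unbounded in $n$. This proves \eqref{per}.

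(i) The tiles of $y$ that meet $[-1,1]$ are described by a word from a finite set and a position in a bounded interval. If two tilings have the same curve and the same word, then by \eqref{per} their positions are equal or differ by at least $2c_2$. So the tilings with a given curve show at most $r$ patterns on $[-1,1]$, where $r$ depends only on $\zeta$.

Suppose that $r+1$ distinct tilings had the same curve. Their images under $Z^{-n}$ would again have a common curve, and for large $n$ they would show $r+1$ distinct patterns on $[-1,1]$. This is impossible.

(ii) Let $x_n=Z^{-n}x$ and $y_n=Z^{-n}y$. By hypothesis, $\Phi_{x_n}-\Phi_{y_n}\to0$ locally uniformly. By compactness, there are pairs $(x_n^*,y_n^*)$ with $\Phi_{x^*_n}=\Phi_{y^*_n}$ whose distance to $(x_n,y_n)$ tends to zero.

For large $n$, the tilings $x_n$ and $y_n$ thus agree on $[-2,2]$ with translates of $x_n^*$ and $y_n^*$ by amounts that tend to zero. It follows that $\Phi_{x_n}=\Phi_{h_{\eps_n}y_n}$ on $[-1,1]$ for some $\eps_n\to0$. Rescaling, we get
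\[
\Phi_x=\Phi_{h_{\cs_n}y}\ \text{ on }[-\theta^n,\theta^n],\qquad \cs_n=\theta^n\eps_n .
\]
Then $\Phi_y(t+\cs_{n+1})-\Phi_y(t+\cs_n)$ is constant on $[-\theta^n,\theta^n]$, and $\cs_{n+1}-\cs_n=o(\theta^n)$. By \eqref{per}, the sequence $\cs_n$ is eventually constant, and its value is the required $\cs$. Uniqueness also follows from \eqref{per}. \qed

\subsection{Proof of Lemma \ref{lem-order}}
We include the argument, which uses Ryzhikov's intertwining method \cite{Ryz}. Let $U_t$ be the unitary operators of the action, and let $\Pi$ denote integration, the Markov operator of the product joining. Since the action is not mixing, there are $t_n\to\infty$ with $U_{t_n}\to\Psi\ne\Pi$ weakly. By the ergodic decomposition,
\[
\Psi=\int U_t\,d\nu(t)+(1-|\nu|)\Pi
\]
for a measure $\nu$ of total mass $|\nu|\in(0,1]$.

The action is not rigid. Indeed, the group $\{U_t\}$ is the whole centralizer, so it is closed. By the open mapping theorem, $t\mapsto U_t$ is then a homeomorphism onto its image. In particular, $\nu$ is not a unit point mass.

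By induction on $k$, it is enough to show that an ergodic joining of $k+1\ge3$ copies is the product measure if all its $k$-dimensional marginals are. Suppose that it is not, and let $J:(L^2)^{\otimes k}\to L^2$ be its Markov operator. Passing to the limit in $U_{t_n}J=JU_{t_n}^{\otimes k}$, we get
\[
\int U_tJ\,d\nu+(1-|\nu|)\Pi=\int J(U_{u_1}\otimes\dots\otimes U_{u_k})\,d\nu^{k}+(1-|\nu|^k)\Pi .
\]
Both sides are ergodic decompositions, and no integrand equals $\Pi$. So $|\nu|=1$, and for $\nu^k$-a.e.\ $(u_1,\dots,u_k)$ there is $t$ such that
\[
J=J(U_{u_1-t}\otimes\dots\otimes U_{u_k-t}).
\]
Since $\nu$ is not a point mass, we may take the $u_i$ not all equal, and then some $u_i-t$ is non-zero. By weak mixing and the mean ergodic theorem, $J$ vanishes on tensor products of functions of zero mean. In view of the assumption on the marginals, $J=\Pi$, a contradiction. \qed

\section{Examples}

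\subsection{Non-Pisot substitutions with minimal self-joinings}
Consider the substitutions
\[
\zeta_m:\quad 0\mapsto0^m1,\qquad 1\mapsto012,\qquad 2\mapsto1,\qquad m\ge3 .
\]
It is shown in \cite[Example 5.1]{BS22} that their spectrum is singular for $m\ge12$. The characteristic polynomial $x^3-(m+1)x^2+(m-2)x+m$ has one root in each of the intervals $(m,m+1)$, $(1,2)$ and $(-1,0)$. So it is irreducible, and \eqref{H} holds with $\theta'\in(1,2)$.

\begin{prop}
For every $m\ge3$, the $\Z$-action and the self-similar flow of $\zeta_m$ have minimal self-joinings of all orders.
\end{prop}

\begin{proof}
Multiplying $\Phi$ by a real constant, we may assume that
\[
(e_0',e_1',e_2')=\bigl(-\theta'/(m-\theta'),\ \theta',\ 1\bigr).
\]
We claim that on a tile of type $0$ the function $\Phi$ attains its maximum only at the left endpoint, and on a tile of type $1$ or $2$ only at the right endpoint. Call these endpoints \emph{marked}. Compare the values of $\Phi$ at the marked endpoints of the subtiles of a tile. In each of the three cases, the largest value occurs only at the marked endpoint of the tile itself. By induction and continuity, the marked endpoint is a maximum point. Any maximum point lies in the subtile containing the marked endpoint, at every depth, so it is unique.

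Suppose that $x,y\in\Omega$ and $\Phi_x=\Phi_y$. Let $t$ be a vertex of level $n$ of $x$, with a tile of type $1$ on its left and a tile of type $0$ on its right. Then $t$ is the maximum point of $\Phi_x$ on the union of these two tiles.

For a suitable fixed $n_0$, the tile $[p,q)$ of $y$ of level $n-n_0$ that contains $t$ lies inside this union. By the claim, it has type $0$ and $p=t$. The same is true for $x$. So $x$ and $y$ share a tile of level $n-n_0$ at every occurrence of $10$ at level $n$. The word $10$ occurs with bounded gaps, and $n$ is arbitrary. Hence, for every $L$, the set of $t$ such that $x$ and $y$ agree on $[t-L,t+L]$ has lower density at least some $c>0$ independent of $L$.

Now let $\lam\in\Jk$, for any $\vec s$, and apply this to the pairs $(\wt x,h_{\cs(x,y)}\wt y)$. The flow moves such a pair diagonally, at a speed bounded above and below. By the ergodic theorem, letting $L\to\infty$, the two tilings are equal with positive probability, and hence almost surely. So $y=h_{D(\lam)}x$ almost surely, and $\lam$ is off-diagonal.

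By Lemma \ref{lem-order}, it remains to check that $T$ is weakly mixing. Let $e^{2\pi i\om}$ be an eigenvalue, and take $\vec s=\vec 1$. The letter counts of the return words $0$, $01$, $012$ generate $\Z^3$. So Host's criterion \cite{Host} gives $\om\vec s_n\to0$ modulo $\Z^3$.

For large $n$, the vector $\om\vec s_n$ therefore differs from an integer vector by an element of the contracting eigenline. Pairing with the eigenvectors of $\Sf$ for $\theta$ and $\theta'$ gives $\om\in\Q(\theta)$ and $\om'=\om$. Since the field is cubic, $\om$ is rational.

If $\om\notin\Z$, then some prime $q$ divides $\vec s_n$ for all large $n$. As $|\det\Sf|=m$, the prime $q$ divides $m$. Modulo $q$ we then have $\vec s_n\equiv(b_{n-1},b_n,b_{n-1})$, where $b_{-1}=b_0=1$ and $b_{n+1}=b_n+2b_{n-1}$. But consecutive terms of this sequence are coprime, a contradiction.
\end{proof}

\subsection{Self-similar interval exchanges and translation flows}
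A self-similar interval exchange is measurably isomorphic to the $\Z$-action of a primitive substitution, whose Perron--Frobenius eigenvalue $\theta$ is the rescaling factor, see \cite[Section 5.2]{BS22}. Similarly, consider a pseudo-Anosov map with orientable foliations and dilatation $\theta$. A Markov partition identifies the translation flow along its unstable foliation with a self-similar substitution flow, up to a linear change of time \cite{Buf}. Theorems \ref{thm1} and \ref{thm2} and Corollary \ref{cor} now give the following.

\begin{corollary}
Suppose that $\theta$ is neither a Pisot nor a Salem number. Then the translation flow is mildly mixing, and it is a finite extension of a flow with minimal self-joinings of all orders. The interval exchange has, up to shifts, only finitely many ergodic self-joinings that are not relatively independent over the Kronecker factor, and these are finite-to-one.
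\end{corollary}

\appendix
\section{On sparse sums of powers of an algebraic integer}

We use a consequence of the Subspace Theorem due to Evertse \cite[Theorem 2]{Ev}. Let $\mathbb K$ be a number field, with its absolute values $|\cdot|_v$ normalized as in the product formula. Let $S$ be a finite set of places containing the archimedean ones, and let $v_0\in S$. For every $n$ and $\eta>0$ there is $c>0$ such that
\begin{equation}\label{evertse}
|x_0+\dots+x_n|_{v_0}\prod_{i=0}^n\prod_{v\in S}|x_i|_v\ \ge\ c\,H^{-\eta}\max_i|x_i|_{v_0}
\end{equation}
for all algebraic integers $x_0,\dots,x_n\in\mathbb K$ with no vanishing non-empty subsum. Here $H$ is the largest modulus of a conjugate of one of the $x_i$. The next argument is in the spirit of \cite{CZ}.

\begin{lemma}\label{lem-sparse}
Let $\vartheta\in\C$ be an algebraic integer with $|\vartheta|>1$, and let $\mathcal B\subset\Z[\vartheta]$ be finite. For every $\eps>0$ there is $C$ such that every non-zero sum
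\[
y=\sum_{i=1}^Nb_i\vartheta^{k_i},\qquad b_i\in\mathcal B,\quad k_1>\dots>k_N\ge0,
\]
satisfies $|y|\ge\exp(-Ce^{\eps N})$.
\end{lemma}

\begin{proof}
After deleting vanishing subsums, we may assume that there are none. We may also assume that $|y|=|\vartheta|^{-m}$ with $m\ge0$. Put $t_i=k_1-k_i$ for $i\le N$, put $t_{N+1}=k_1+m$, and let
\[
Y_i=\sum_{p\le i}b_p\vartheta^{t_i-t_p}.
\]
This is a non-zero algebraic integer whose conjugates are at most $e^{C(t_i+1)}$ in modulus. Hence
\begin{equation}\label{liou}
|\mathrm{Norm}(Y_i)|\le e^{C(t_i+1)},\qquad|Y_i|\ge e^{-C(t_i+1)} .
\end{equation}
Since $Y_j\vartheta^{k_j}=y-\sum_{p>j}b_p\vartheta^{k_p}$, we also have
\begin{equation}\label{tail}
|Y_j|\le C|\vartheta|^{t_j-t_{j+1}},\qquad 1\le j\le N .
\end{equation}

Fix an integer $L$, and let $i\le j\le\min(N,i+L-1)$. Apply \eqref{evertse} to the sum
\[
Y_j=Y_i\vartheta^{t_j-t_i}+\sum_{i<p\le j}b_p\vartheta^{t_j-t_p},
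\]
which has at most $L$ terms. We take $\mathbb K=\Q(\vartheta)$, let $v_0$ be the place of the given embedding, and let $S$ consist of the archimedean places and the places dividing $\vartheta$.

Since $\prod_{v\in S}|\vartheta|_v=1$, the double product in \eqref{evertse} is at most $C^L|\mathrm{Norm}(Y_i)|$. Also $H\le e^{C(t_j+1)}$. Taking $\eta$ small and using \eqref{liou}, we obtain
\[
|Y_j|\ge c_L\,e^{-Ct_i}|\vartheta|^{t_j/2},
\]
with $C$ independent of $L$. Compare this with \eqref{tail} and use $t_j\le t_{j+1}$. We get
\[
t_{j+1}\le C_0t_i+C_L,
\]
where $C_0\ge2$ does not depend on $L$.

Starting from $t_1=0$ and advancing $L$ indices at a time, we find $m\le t_{N+1}\le C_L'\,C_0^{N/L}$. It remains to choose $L$ with $C_0^{1/L}\le e^\eps$.
\end{proof}

\end{document}
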